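\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sli}{\mathcal{P}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Stab}{\on{Stab}}
\newcommand{\per}{\on{per}}
\newcommand{\Br}{\on{Br}}
\newcommand{\fib}{\on{fib}}
\newcommand{\re}{\on{Re}}
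\newcommand{\im}{\on{Im}}
\newcommand{\eu}[1]{\langle #1\rangle}

\title[Contractibility and Harder--Narasimhan data]{Contractibility and Harder--Narasimhan data for Calabi--Yau categories of acyclic quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stability conditions on the Calabi--Yau-$N$ category of an arbitrary finite acyclic quiver, for every $N\ge3$. We parametrize a fundamental domain for the spherical twist group by the Harder--Narasimhan filtration of the Ginzburg dg algebra. This shows that the principal component of the stability space is homotopy equivalent to the universal cover of the noncrossing partition complex. Together with recent theorems on Artin groups, it follows that this component is contractible, in all Euclidean and wild types.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength\parindent{0pt}
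\setlength{\parskip}{5pt}

%=========================================================
\section{Introduction}
%=========================================================
\subsection{Stability conditions}

Bridgeland \cite{B1} attaches a complex manifold $\Stab\D$ to a triangulated category $\D$, and he asked whether such manifolds are contractible \cite{B3}. For the Calabi--Yau-2 category of a quiver, a component of $\Stab\D$ covers the regular orbit space of the Weyl group \cite{B2,I2}. For this reason Qiu and Zhang \cite{QZ} regard the contractibility conjecture as a categorical $K(\pi,1)$-conjecture. They approach it for the derived categories of Euclidean quivers, where they describe the total semi-stability conditions by linear data and contract those data.

The conjecture is false for general triangulated categories \cite{CHQY}. We prove it for the Calabi--Yau-$N$ categories $\D_N(Q)$ of all acyclic quivers $Q$, with $N\ge3$. Two methods that work elsewhere are unavailable here. The central charge no longer exhibits the stability space as a covering of the regular orbit space, as it does for $N=2$. And outside Dynkin type, the hearts of finite length do not account for the whole space.

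\subsection{Harder--Narasimhan data}

Let $\Gamma$ be the Calabi--Yau-$N$ Ginzburg dg algebra of $Q$ and let $\D=\D_N(Q)$ be its finite-dimensional derived category. Its standard heart is $\h=\on{mod}\CC Q$. The \emph{principal component} $\Stab^\circ\D$ is the one containing the stability conditions with heart $\h$. The Artin group $\Br Q$ acts by spherical twists. Put $m=N-2$ and
\[
 U=\{(Z,\sli)\in\Stab\D\mid \h\subset\sli(0,m+1)\}.
\]
Although $\Gamma$ is not an object of $\D$, it has a Harder--Narasimhan (HN) filtration for each stability condition. For $\sigma\in U$, we show that the factors of phase less than $m$ produce a semi-orthogonal sequence $V_1,\ldots,V_k$ of wide subcategories of $\h$, together with a decomposition
\[
 Z=\sum_{j=1}^k e^{\ii\pi\phi_j}\eu{-,d_j}+\sum_{i\in J}\zeta_i\dim_i .
\]
Here $\eu{-,-}$ is the Euler form of $Q$, the $\phi_j$ are the phases, $d_j$ is a positive vector of $V_j$, and $J$ is the set of vertices outside the support of the $V_j$. We call this the \emph{HN datum} of $\sigma$ (Definition~\ref{def:datum}).

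\begin{theorem}\label{thm:0}
Let $Q$ be a finite acyclic quiver, let $N\ge3$ and let $\D=\D_N(Q)$.
\begin{itemize}
\item Every HN datum comes from exactly one stability condition in $U$.
\item The translates $gU$, for $g\in\Br Q$, are pairwise disjoint and have dense union in $\Stab^\circ\D$. The space $\Stab^\circ\D$ is homotopy equivalent to the universal cover of the interval complex of noncrossing partitions of $Q$.
\item The principal component $\Stab^\circ\D$ is contractible.
\end{itemize}
\end{theorem}

The first statement carries most of the work. It says that the phases $\phi_j$ can be moved independently, subject only to their order, whatever walls are crossed on the way. This freedom gives an open cover of $\Stab^\circ\D$ with contractible intersections.

\begin{corollary}\label{cor:0}
The Artin group $\Br Q$ acts freely and properly discontinuously on $\Stab^\circ\D_N(Q)$, and the quotient is a $K(\Br Q,1)$.
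\end{corollary}

We use three theorems on Artin groups from recent preprints, stated in \S\ref{sec:artin}: the $K(\pi,1)$-theorem \cite{O1}, the comparison of the interval complex with the orbit configuration space \cite{DPS}, and a faithfulness theorem for zigzag algebras \cite{O2}. We do not decide whether $\Stab\D$ has other components.

The closest earlier results and ideas are the following.
\begin{itemize}
\item For Dynkin quivers, contractibility is due to Qiu and Woolf \cite{QW}; see also \cite{BQS,I1} for type $A$.
\item For type $\widetilde{A_{p,q}}$, contractibility for $N=3$ is due to Qiu \cite{Q}, and Wang \cite{W} describes the Calabi--Yau-$N$ spaces by quadratic differentials. These arguments need a surface model. We know of no earlier treatment of type $\widetilde{E_n}$ or of general wild quivers.
\item King and Qiu \cite{KQ} show that, among the hearts reached by simple tilts, those between $\h$ and $\h[N-2]$ form a fundamental domain for the twist group. The set $U$ is modelled on this interval.
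\item Chains of wide subcategories occur in the classification of t-structures on hereditary categories \cite{SvR}. HN data also resemble Bessis' labelled configurations in finite type \cite{Be}. Convexity of the fibres of $Z\mapsto\im Z$ is used systematically by Li \cite{L}.
\end{itemize}

%=========================================================
\section{Preliminaries}
%=========================================================
We work over $\CC$ and write $D$ for the linear dual. We will use the following fact several times.
\begin{itemize}
\item[$\bigstar$] Let $B$ be a manifold and let $Y\subset B\times\RR^r$ be open, with nonempty convex fibres over $B$. Then $Y\to B$ is a homotopy equivalence.
\end{itemize}
Indeed, a partition of unity gives a section, and $Y$ retracts linearly onto it.

\subsection{Stability conditions on triangulated categories}

A stability condition $\sigma=(Z,\sli)$ is understood as in \cite{B1}, and is required to have the \emph{support property}: for some $\varepsilon>0$, all semistable $E$ satisfy $|Z(E)|\ge\varepsilon\|[E]\|$. Here $\|\cdot\|$ is a fixed norm on $K(\D)_\RR$. By the deformation theorem \cite{B1,Ba}, a neighbourhood of $\sigma$ maps homeomorphically onto a ball around $Z$ whose radius depends only on $\varepsilon$. The constant $\varepsilon$ can be chosen locally uniformly, and the extreme HN phases of an object are continuous in $\sigma$.

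For $a\in\RR$, the \emph{rotation} $\sigma_a$ has central charge $e^{-\ii\pi a}Z$ and slicing $\phi\mapsto\sli(\phi+a)$. We write $E_{>\phi}\to E\to E_{\le\phi}$ for the truncation triangle at phase $\phi$.

\subsection{Acyclic quivers and admissible subcategories}

Let $Q$ be a finite acyclic quiver, not necessarily connected. Put $A=\CC Q$, $\h=\on{mod}A$ and $K=K(\h)$. Write $S_i,P_i,I_i$ for the simple, projective and injective modules. Let $\dim_i=\eu{-,I_i}$ and $\dim=\sum\dim_i$.

A full subcategory of $\h$ is \emph{wide} if it is closed under kernels, cokernels and extensions. We call a wide subcategory $W$ \emph{admissible} if it is generated by a rigid module or, equivalently, by an exceptional sequence. Perpendicular categories are taken with respect to $\Hom$ and $\Ext^1$. The following facts are standard \cite{GL,CB,HK}.
\begin{itemize}
\item $W$ is equivalent to the module category of an acyclic quiver, and is determined by the sublattice $K(W)\subset K$. The categories $W^\perp$ and ${}^\perp W$ are admissible, and $K=K(W)\oplus K(W^\perp)$.
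\item The inclusion $\D^b(W)\subset\D^b(A)$ has a left adjoint $l_W$, with triangles
\[
 f_WX\to X\to l_WX,\qquad f_WX\in\D^b({}^\perp W).
\]
The object $A_W=l_WA$ is a projective generator of $W$, and $f_WA$ generates $\D^b({}^\perp W)$. The functor $f_W$ restricts to an equivalence $\D^b(W^\perp)\to\D^b({}^\perp W)$.
\item Every exceptional sequence can be completed, and any two exceptional sequences generating $W$ are related by mutations.
\end{itemize}
If $X$ is a module, a projective resolution shows that $l_WX$ and $f_WX$ are cones of maps in $\on{add}A_W$ and $\on{add}f_WA$ respectively.

A sequence $V_1,\ldots,V_k$ of nonzero admissible subcategories is \emph{semi-orthogonal} if $V_j\subset V_i^\perp$ for $i<j$. Such sequences correspond to chains $0=W_0\subsetneq\cdots\subsetneq W_k$ of admissible subcategories, where $W_j$ is generated by $V_1,\ldots,V_j$ and $V_j=W_j\cap W_{j-1}^\perp$.

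A real functional $\theta$ on $K$ defines a torsion pair $(\T_\theta,\F_\theta)$ in $\h$, cf.\ \cite{BKT}:
\[
 \T_\theta=\{Y\mid\theta<0\text{ on nonzero quotients of }Y\},\quad
 \F_\theta=\{Y\mid\theta\ge0\text{ on submodules of }Y\}.
\]
A module $Y$ is \emph{$\theta$-semistable} if $Y\in\F_\theta$ and $\theta(Y)=0$. Every definition and result for $\h$ will also be applied to its admissible subcategories.

\subsection{Calabi--Yau categories}

Fix $N\ge3$ and put $m=N-2$. The Ginzburg dg algebra $\Gamma$ is the graded path algebra on the arrows $\alpha$ of $Q$ in degree $0$, reverse arrows $\alpha^*$ in degree $-m$, and a loop in degree $-m-1$ at each vertex. The differential sends the sum of the loops to $\sum_\alpha[\alpha,\alpha^*]$. Thus $\Gamma$ is finite-dimensional in each degree, $H^0\Gamma=A$, and $H^j\Gamma=0$ for $-m<j<0$.

The category $\D=\D_N(Q)$ of dg modules with finite-dimensional total cohomology lies in $\per\Gamma$. It has a bounded t-structure with heart $\h$, and $H^j(E)=\Hom(\Gamma,E[j])$. We view objects of $\D^b(A)$ in $\D$ by restriction along $\Gamma\to A$. By \cite{K}, see also \cite{KQ},
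\begin{align}
 \Hom(E,P)&\cong D\Hom(P,E[N]) && (E\in\D,\ P\in\per\Gamma),\label{eq:CY}\\
 \Hom_\D(X,Y)&\cong\Hom_A(X,Y)\oplus D\Hom_A(Y,X[N]) && (X,Y\in\D^b(A)).\label{eq:imm}
\end{align}
So for modules, $\Ext^j_\D=\Ext^j_A$ when $j\le m$. In particular, an object of $\D$ with cohomology in $m$ consecutive degrees is the direct sum of its shifted cohomologies.

An exceptional module $\gamma$ is spherical in $\D$. Its inverse twist
\[
 t_\gamma P=\fib\big(P\to D\Hom^\bullet(P,\gamma)\otimes\gamma\big)
\]
is an autoequivalence of $\per\Gamma$ \cite{ST}. It preserves $\D$ and induces the identity on the cluster category $\mathcal{C}=\per\Gamma/\D$. Twists satisfy $t_{g\gamma}\cong gt_\gamma g^{-1}$.

\subsection{Artin groups}\label{sec:artin}

The Artin group $\Br Q$ has a generator $b_i$ for each vertex. Two generators commute if no arrow joins their vertices, and satisfy the braid relation if exactly one arrow does. There are no other relations. It acts on $\per\Gamma$ by $b_i\mapsto t_{S_i}$. Let $\deg\colon\Br Q\to\ZZ$ send each $b_i$ to $1$. For a set $T$ of vertices, the subgroup $\Br T$ generated by $T$ is the Artin group of the full subquiver on $T$ \cite{vdL}.

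The \emph{interval complex} $\mathbf{K}$ has one $k$-simplex for each semi-orthogonal sequence $V_1,\ldots,V_k$. Its faces are obtained by omitting the first or last term, or by merging two neighbours. Admissible subcategories correspond to noncrossing partitions in the Weyl group, by multiplying the reflections in a generating exceptional sequence \cite{IT,IS,HK}. So $\mathbf{K}$ is the interval complex of \cite{PS}.

\begin{theorem}[{\cite[Theorem~A]{DPS}}]\label{thm:DPS}
For every Coxeter group of finite rank and every Coxeter element, the interval complex is homotopy equivalent to the orbit configuration space, and hence to the Salvetti complex.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{O1}}]\label{thm:O1}
The Salvetti complex of every Artin group of finite rank is aspherical.
\end{theorem}

Let $\widehat Q$ be an acyclic quiver obtained from $Q$ by adding two vertices $f$ and $o$, each joined by one arrow to every other vertex. Its \emph{zigzag algebra} has a basis consisting of idempotents $e_v$, arrows $\alpha,\alpha^*$ of degree one, and loops $\omega_v$ of degree two. The products $\alpha\alpha^*$ and $\alpha^*\alpha$ are the loops at the two ends of $\alpha$, and all other products of two arrows vanish. The group $\Br Q$ acts by twists on the bounded homotopy category of graded projective modules over this algebra.

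\begin{theorem}[\cite{O2}]\label{thm:O2}
Suppose that at most two arrows join any two vertices of $Q$. Then the isomorphism class of the graded projective module at $f$ has trivial stabilizer in $\Br Q$.
\end{theorem}

This is the identity $H(S,1)=A_X$ stated in \cite[\S1.2]{O2}, for $X=\varnothing$ and Coxeter labels in $\{2,3,\infty\}$.

%=========================================================
\section{Spherical twists}
%=========================================================
\subsection{Faithfulness}

We transfer Theorem~\ref{thm:O2} to $\D$ and remove its restriction on the number of arrows. If $Q'\subset Q$ is a full subquiver, then $\D_N(Q')$ is the full subcategory of $\D_N(Q)$ generated by its simples, compatibly with twists.

\begin{proposition}\label{pp:faithful}
If $g\in\Br Q$ satisfies $gS_v\cong S_v$ for all vertices $v$, then $g=1$.
\end{proposition}
\begin{proof}
We use induction on the number of pairs of vertices joined by at least three arrows.

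\textbf{Case I: there is no such pair.} Consider $X=gS_f$ in $\D_N(\widehat Q)$. For $v$ in $Q$, the groups $\Hom^{\le0}(X,S_v)$ and $\Hom^{\le0}(S_v,X)$ vanish, because they do for $S_f$. The composition factors of $H^\bullet(X)$ are one copy of $S_f$ in degree zero and copies of the $S_v$. Looking at the extreme cohomologies shows that $X$ is a module. Its top and socle are both $S_f$, so $X\cong S_f$.

The Ginzburg algebra of $\widehat Q$ is the cobar construction on the dual of a graded algebra $R$. This algebra has the same basis and products as the zigzag algebra, except that all the products $\alpha^*\alpha$ may carry a minus sign, and $\alpha,\alpha^*$ have degrees $1,N-1$. Koszul duality gives $\D_N(\widehat Q)\simeq\per R$, sending simples to projectives.

Give $\alpha$ and $\alpha^*$ the bidegrees $(1,0)$ and $(0,1)$. Then $R$ is a twist of the zigzag algebra by a bicharacter of $\ZZ^2$, so their categories of bigraded projectives are equivalent. Totalization sends complexes of bigraded projectives to $\per R$. It commutes with twists and preserves the number of generators of a minimal complex. Hence the image under $g$ of the projective at $f$ has a minimal complex with one generator. This must be the original generator, since twists at vertices of $Q$ do not affect generators at $f$. Theorem~\ref{thm:O2} gives $g=1$.

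\textbf{Case II: $i$ and $j$ are joined by $l\ge3$ arrows.} Let $x_v(E)=\sum_k\dim_vH^k(E)$. Only the twist at $v$ changes $x_v$. Let $T=Q_0\setminus\{j\}$ and $T'=Q_0\setminus\{i\}$. We claim that
\begin{equation}\label{eq:ping}
 h\in\Br T\setminus\Br(T\cap T'),\quad x_j(E)>x_i(E)\quad\Longrightarrow\quad x_i(hE)>x_j(hE)=x_j(E).
\end{equation}

Attach one incoming and one outgoing leaf to each vertex of $T$. Let $\Gamma^\flat$ be the Ginzburg algebra of the resulting quiver, with the loops at the leaves omitted. A dg $\Gamma$-module $E$ gives a dg $\Gamma^\flat$-module $E^\flat$. It has the same spaces on $T$. At the incoming leaf of $v$ it has the direct sum of the spaces at the sources of the arrows entering $v$ from outside $T$, and similarly at the outgoing leaf.

For $v\in T$, the standard resolution of $S_v$ computes $\Hom^\bullet(S_v,E)$ and $\Hom^\bullet(S_v,E^\flat)$ by the same complex $E_v\to\bigoplus E_w\to E_v$, with one summand for each arrow of $Q$ at $v$. Dually, $\Hom^\bullet(E,S_v)=\Hom^\bullet(E^\flat,S_v)$. So $E\mapsto E^\flat$ commutes with the twist and the inverse twist at $v$. Fix a word for $h$ and use it to define $h$ on $\Gamma^\flat$-modules.

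Since $\Gamma$ is a cobar construction, homotopy transfer lets us assume that $E$ has zero differential. One leaf of $i$ then carries a space of dimension $lx_j(E)$, with one map to and one map from a space of dimension $x_i(E)$. Let $L$ be the simple module at this leaf. Choose a maximal graded subspace in the kernel of the first map that meets the image of the second trivially. It splits off from $E^\flat$ at least $lx_j(E)-2x_i(E)>x_j(E)$ shifted copies of $L$. So \eqref{eq:ping} holds provided that $x_i(hL)>0$.

Suppose that $x_i(hL)=0$. Let $Q'$ consist of $T$ and a new vertex $u$ joined to $i$ by two arrows, oriented like those between $j$ and $i$. The same construction for $Q'$ gives $S_u^\flat=L^{\oplus2}$, so $x_i(hS_u)=0$. Now $hS_u$ is indecomposable, and $S_u$ is orthogonal to all other simples except $S_i$. Therefore $hS_u\cong S_u$, and the commutator of $h$ and $b_u$ acts trivially on $\D_N(Q')$. By induction it is trivial in $\Br Q'$. But $\Br Q'$ is the HNN extension of $\Br T$ whose stable letter $b_u$ centralizes $\Br(T\cap T')$. Britton's lemma gives $h\in\Br(T\cap T')$, a contradiction. This proves \eqref{eq:ping}, and the same holds with $i$ and $j$ exchanged.

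Finally, $\Br Q$ is the amalgam of $\Br T$ and $\Br T'$ over $\Br(T\cap T')$. Suppose $g\notin\Br(T\cap T')$, and write it as a reduced word whose rightmost factor is, say, in $\Br T$. Apply the factors to $S_j$ one at a time. By \eqref{eq:ping}, $\max(x_i,x_j)$ increases at each step, which contradicts $gS_j\cong S_j$. So $g\in\Br(T\cap T')$, and $g=1$ by induction.
\end{proof}

\subsection{Twists along admissible subcategories}

We now identify $\Br Q$ with a group of autoequivalences. If $\gamma$ is exceptional and $Y\in\D^b(\gamma^\perp)$, then $t_\gamma Y\cong f_\gamma Y$ by \eqref{eq:imm}. So mutation of exceptional sequences is given by twisting, and $t_\gamma$ is conjugate in $\Br Q$ to a generator.

For an admissible $W$, choose a generating exceptional sequence with $\gamma_j\in\gamma_i^\perp$ for $i<j$, and put $t_W=t_{\gamma_1}\cdots t_{\gamma_r}$. This product is invariant under mutation, so it depends only on $W$. We have
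\begin{equation}\label{eq:mult}
 \deg t_W=\on{rank}K(W),\qquad t_W=t_{W'}\,t_{W\cap W'^\perp}\quad\text{for }W'\subset W .
\end{equation}
Put $\Gamma_W=\fib(\Gamma\to A\to A_W)$. It is the homotopy pullback of $f_WA\to A$ along $\Gamma\to A$, so there is a triangle
\begin{equation}\label{eq:GW}
 \tau^{<0}\Gamma\to\Gamma_W\to f_WA.
\end{equation}

\begin{lemma}\label{lem:twist}
Let $W$ be admissible.
\begin{enumerate}
\item $t_WY\cong f_WY$ for $Y\in\D^b(W^\perp)$, and $t_W\Gamma\cong\Gamma_W$.
\item A module $Y$ lies in $W$ if and only if $\Hom^{\le0}(\Gamma_W,Y)=0$. In particular, $t_W$ determines $W$.
\item $t_W^{-1}A_W[m+1]$ is a module that generates $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $\gamma=\gamma_1$ and $W'=W\cap\gamma^\perp$, so that $f_W=f_\gamma f_{W'}$. The first claim follows by induction on the rank. For the second, note that $\Hom_A^\bullet(A,\gamma)=\Hom^\bullet(\Gamma,\gamma)$, and that $\Hom_A^\bullet(A_{W'},\gamma)=\Hom_\D^\bullet(A_{W'},\gamma)$ by \eqref{eq:imm}. By the five lemma, $\Hom_A^\bullet(f_{W'}A,\gamma)\to\Hom^\bullet(\Gamma_{W'},\gamma)$ is bijective. Hence $t_\gamma\Gamma_{W'}$ is the fibre of the composite $\Gamma_{W'}\to f_{W'}A\to l_\gamma f_{W'}A$. This fibre is the pullback of $f_WA$ along $\Gamma\to A$.

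(2) The vanishing says that $\Hom(A_W,Y)\to\Hom(A,Y)$ is bijective and $\Ext^1(A_W,Y)=0$. Equivalently, $\Hom_A^\bullet(f_WA,Y)=0$.

(3) By \eqref{eq:imm}, $\Hom_\D^\bullet(A_W,A_W)$ lives in degrees $0$ and $N$. It follows that $H^\bullet(t_W^{-1}A_W)=\Hom^\bullet(\Gamma_W,A_W)$ lives in degree $N-1=m+1$. The resulting module lies in $W$, since the $t_{\gamma_i}^{\pm1}$ preserve the objects with cohomology in $W$. It is rigid and has as many non-isomorphic summands as $A_W$, so it generates $W$.
\end{proof}

%=========================================================
\section{Harder--Narasimhan data: the prototype}
%=========================================================
\subsection{The standard window}

Recall that $U$ consists of the stability conditions with $\h\subset\sli(0,m+1)$. It is open, because $\h$ has finitely many simples. Passing to orthogonals shows that
\begin{equation}\label{eq:U}
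 \sigma\in U\iff\Hom(\Gamma,\sli(\psi))=0\text{ for all }\psi\notin(0,m+1).
\end{equation}
Linear duality is an anti-equivalence $\D_N(Q)\to\D_N(Q^{\mathrm{op}})$. Transport stability conditions along it, replacing each phase $\phi$ by $m+1-\phi$. This preserves $U$, reverses rotations, and exchanges twists with their inverses. We refer to it as \emph{duality}.

For any $\sigma$, the truncations extend to $P\in\per\Gamma$. Put $P_{\le\phi}=(\tau^{\ge-r}P)_{\le\phi}$ for $r\gg0$, and $P_{>\phi}=\fib(P\to P_{\le\phi})$. Then $\Hom(P_{>\phi},\sli(\le\phi))=0$, and $P$ has finitely many HN phases below any bound.

The next proof adapts the fundamental domain argument of Amiot \cite{A}.

\begin{lemma}\label{lem:disjoint}
We have $\on{End}(\Gamma)=\on{End}_{\mathcal C}(\Gamma)$, and the sets $gU$, for $g\in\Br Q$, are pairwise disjoint.
\end{lemma}
\begin{proof}
Let $\sigma\in U\cap gU$, and let $P,P'$ be summands of $\Gamma\oplus g\Gamma$. By \eqref{eq:U} and \eqref{eq:CY},
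\[
 \Hom(P,\sli(\le0))=0=\Hom(\sli(>0),P'[1]).
\]
We show that $\Hom(P,P')=\Hom_{\mathcal C}(P,P')$. A map $P\to P'$ that factors through $E\in\D$ factors through $E_{>0}$, and so vanishes. A morphism in $\mathcal C$ is a roof $P\to P''\leftarrow P'$, where the second map has cone $E\in\D$. The map $E\to P'[1]$ factors through $E_{\le0}$, so we may assume $E\in\sli(\le0)$. Then $P\to P''$ lifts to $P'$.

Taking $g=1$ gives the first claim. In general, $g$ is the identity on $\mathcal C$, so it fixes each indecomposable summand of $\Gamma$ up to isomorphism. Hence it fixes each $S_i$, and $g=1$ by Proposition~\ref{pp:faithful}.
\end{proof}

For the rest of this section, fix $\sigma=(Z,\sli)\in U$ and put $\A=\sli(0,1]$.

\begin{lemma}\label{lem:coh}
Every $E\in\A$ has cohomology in degrees $0,\ldots,m$, and $H^j(E)[-j]\in\A$ for all $j$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:U}. The object $\tau^{\ge1}E$ is an extension of $H^0(E)[1]$ by $E$, so it lies in $\sli(>0)$. Likewise, $\tau^{\le m-1}E$ is an extension of $E$ by $H^m(E)[-m-1]$, so it lies in $\sli(\le1)$. Both split into their shifted cohomologies. The two remaining bounds, on $H^0(E)$ and $H^m(E)$, hold because $\sigma\in U$.
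\end{proof}

\begin{lemma}\label{lem:jump}
Let $\sigma'=(Z',\sli')$ be a stability condition with $\sli(>1)\subset\sli'(>0)\subset\sli(>0)$, and take truncations with respect to $\sigma'$.
\begin{enumerate}
\item If $X$ is a module or $X=\Gamma$, then $X_{\le0}$ is a module.
\item There is an admissible $V$ with $\Gamma_{\le0}\cong A_V$ and $\Gamma_{>0}\cong\Gamma_V$.
\item $\sigma'_a\in t_VU$ for all small $a>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The $\sigma$-truncation of $X$ at phase $1$ represents $\Hom(X,-)$ on $\A$, and $M=X_{\le0}$ is a quotient of it in $\A$. So $X\to M$ factors through no proper subobject of $M$. But it factors through $H^0(M)$, which is a subobject by Lemma~\ref{lem:coh}.

(2) Let $M=\Gamma_{\le0}$. Since $\Hom^{\le0}(\Gamma_{>0},M)=0$, the module $M$ is rigid and $\Hom(M,M)\to\Hom(A,M)$ is bijective. Let $V$ be generated by $M$. Then the fibre of $A\to M$ is left orthogonal to $V$, so $M=l_VA$.

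(3) Let $E\in\sli'(\psi)$. If $\psi\le0$, then $\Hom(\Gamma_V,E)=0$, and this persists for small $\psi>0$ because the HN phases are discrete. If $\psi>m+1$, then $\Hom(\Gamma,E)=0$ and $\Hom(M[-1],E)=D\Hom(E,M[m+1])=0$, so again $\Hom(\Gamma_V,E)=0$. Now apply \eqref{eq:U} and Lemma~\ref{lem:twist}(1).
\end{proof}

\begin{lemma}\label{lem:tors}
Let $V$ be admissible, with $V\subset\sli(0,2)$ and $Y_{\le1}\in V$ for all $Y\in V$. Then $Y_{>1}\in V$ for all $Y\in V$, and $(V\cap\sli(1,2),\,V\cap\A)$ is the torsion pair $(\T_\theta,\F_\theta)$ of $V$ for $\theta=\im Z$.
\end{lemma}
\begin{proof}
The cokernel of $Y\to Y_{\le1}$ is $H^1(Y_{>1})$. It lies in $V$, and in $\sli(2,3]$ by Lemma~\ref{lem:coh}, so it is zero. Thus we get a torsion pair. The functional $\theta$ is negative on its nonzero torsion objects and nonnegative on its torsion-free objects, so the pair is $(\T_\theta,\F_\theta)$.
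\end{proof}

\subsection{Harder--Narasimhan datum}

A \emph{chamber vector} of an admissible $V$ is a vector $d\in K(V)_\RR$ with two properties. Its coordinates in the basis of simples of $V$ are positive. And for all $d'$ near $d$, the category $V$ has no nonzero $\eu{-,d'}$-semistable object.

Let $0<\phi_1<\phi_2<\cdots$ be the HN phases of $\Gamma$ with respect to $\sigma$.

\begin{proposition}\label{pp:HN}
There are nonzero admissible subcategories $V_1,V_2,\ldots$ and chamber vectors $d_j$ of $V_j$ with the following properties, where $g_j=t_{V_1}\cdots t_{V_j}$ and $g_0=1$.
\begin{enumerate}
\item $\Gamma_{>\phi_j}\cong g_j\Gamma$, and $Z\circ g_{j-1}=e^{\ii\pi\phi_j}\eu{-,d_j}$ on $K(V_j)$.
\item For $a\ge0$, we have $\sigma_a\in gU$ if and only if $a$ is not an HN phase and $g=g_j$, where $j$ is the number of HN phases below $a$.
\item The $V_j$ with $\phi_j\le m$ form a semi-orthogonal sequence.
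\item For $0\le\phi\le m$, let $W=W(\phi)$ be generated by the $V_j$ with $\phi_j\le\phi$. Then
\begin{gather*}
 A_W\in\sli(\le\phi),\qquad f_WA\in\sli(>\phi),\\
 \h\cap\sli(\le\phi)\subset W\subset\sli(\le\phi+1),\qquad \h\cap\sli(>\phi+1)\subset{}^\perp W.
\end{gather*}
\item If $\phi\in(0,m)$ is not an HN phase, then $W(\phi)$ is constant near $\sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
If $a\ge0$ is not an HN phase and $\Gamma_{>a}\cong g\Gamma$, then $\sigma_a\in gU$. This is the computation in Lemma~\ref{lem:jump}(3). So, after rotating and translating, it suffices to prove (1) for $j=1$ and $\phi_1<1$.

Lemma~\ref{lem:jump}, applied to $\sigma'=\sigma_{\phi_1}$, gives $V=V_1$ with $A_V\in\sli(\phi_1)$ and $\Gamma_{>\phi_1}\cong t_V\Gamma$. The indecomposable projectives of $V$ form a basis of $K(V)$. So $Z=e^{\ii\pi\phi_1}\eu{-,d}$ on $K(V)$, for a vector $d$ with positive coordinates. Each $Y\in V$ is the cone of a map in $\sli(\phi_1)$, so $Y_{\le1}\in\sli(\phi_1)$ and $Y_{>1}\in\sli(\phi_1+1)$. The first lies in $V$ by Lemmas~\ref{lem:jump}(1) and~\ref{lem:twist}(2), and then so does the second by Lemma~\ref{lem:tors}. The support property gives $\varepsilon>0$, independent of $Y$, with
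\[
 \eu{Y_{>1},d}\le-\varepsilon\dim Y_{>1},\qquad \eu{Y_{\le1},d}\ge\varepsilon\dim Y_{\le1}.
\]
Hence $d$ is a chamber vector.

Statement (2) now follows from Lemma~\ref{lem:disjoint}. The value $a=\phi_j$ is excluded because $gU$ is open and $g_{j-1}\ne g_j$.

For (3), assume inductively that $V_1,\ldots,V_{j-1}$ is semi-orthogonal and generates $W$. Then $g_{j-1}=t_W$ and $t_WA_{V_j}\in\sli(\phi_j)$. Let $M$ be the module in Lemma~\ref{lem:twist}(3). For $r=0,1$ we have
\[
 \Ext^r_A(M,A_{V_j})=\Hom(A_W[m+1-r],\,t_WA_{V_j})=0,
\]
since $A_W[m+1-r]\in\sli(>m)$. Thus $V_j\subset W^\perp$.

For (4), we know that $\Gamma_{>\phi}\cong\Gamma_W$. So the canonical map $\Gamma_W\to\Gamma$ factors through $\Gamma_{>\phi}$, by an endomorphism of $t_W\Gamma$ that is invertible in $\mathcal C$. It is invertible by Lemma~\ref{lem:disjoint}, and so $\Gamma_{\le\phi}\cong A_W$. Objects of $\sli(\le m)$ have cohomology in degrees greater than $-m$, so \eqref{eq:GW} gives $f_WA\in\sli(>\phi)$. The first inclusion follows from Lemma~\ref{lem:twist}(2). The other two hold because $A_W\in\sli(\le\phi)$ is a projective generator of $W$.

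For (5), the conditions $A_W\in\sli(<\phi)$ and $t_W\h\subset\sli(>\phi)$ are open, and they imply $\Gamma_{>\phi}\cong\Gamma_W$.
\end{proof}

For a set $J$ of vertices, let $\h_J$ be the category of modules that vanish on $J$.

\begin{definition}\label{def:datum}
An \emph{HN datum of width $m$} on $\h$ is a tuple $\mu=((V_j,\phi_j,d_j)_{j=1}^k;(\zeta_i)_{i\in J})$, with $k\ge0$, where
\begin{itemize}
\item $V_1,\ldots,V_k$ is a semi-orthogonal sequence generating $\h_J$;
\item $0<\phi_1<\cdots<\phi_k<m$, and $d_j$ is a chamber vector of $V_j$;
\item each $\zeta_i$ is a nonzero complex number with argument in $[\pi m,\pi(m+1))$.
\end{itemize}
We call $J$ the \emph{tail} of $\mu$, and $W_1\subset\cdots\subset W_k=\h_J$ its \emph{chain}. Its \emph{charge} is
\begin{equation}\label{eq:charge}
 Z_\mu=\sum_{j=1}^ke^{\ii\pi\phi_j}\eu{-,d_j}+\sum_{i\in J}\zeta_i\eu{-,I_i}.
\end{equation}
\end{definition}

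\begin{proposition}\label{pp:datum}
The triples $(V_j,\phi_j,d_j)$ of Proposition~\ref{pp:HN} with $\phi_j<m$ belong to a unique HN datum $\mu(\sigma)$ with charge $Z$. Its tail satisfies $P_i\in\sli[m,m+1)$ for $i\in J$.
\end{proposition}
\begin{proof}
Let $W$ be generated by these $V_j$. By Proposition~\ref{pp:HN}(4), $f_WA\in\sli(\ge m)$, so $H^1(f_WA)=0$ by \eqref{eq:U}. Hence $A\to A_W$ is surjective and $f_WA$ is a projective module. If its indecomposable summands are the $P_i$ with $i\in J$, then $W=\h_J$. These $P_i$ are the indecomposable projectives of ${}^\perp W$. The corresponding simples $\widetilde S_i$ of ${}^\perp W$ are cones of maps in $\on{add}f_WA$, so they lie in $\sli[m,m+1)$. Formula \eqref{eq:charge} forces $\zeta_i=Z(\widetilde S_i)$, and with this choice $Z_\mu=Z$ on $K({}^\perp W)$.

For $x\in K(V_j)$, the class $y=g_{j-1}x$ lies in $K(W_j)\cap K({}^\perp W_{j-1})$ and is congruent to $x$ modulo $K(W_{j-1})$, by Lemma~\ref{lem:twist}(1). Therefore $Z_\mu(y)=e^{\ii\pi\phi_j}\eu{x,d_j}=Z(y)$. These classes, together with $K({}^\perp W)$, span $K$.
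\end{proof}

Data can be cut along a member $W$ of their chain. The result is a datum on $W$ with empty tail, and a datum on $W^\perp$ whose tail involves only injectives of $\h$. Conversely, two such data can be concatenated if all phases of the first are smaller than all phases of the second. If we write $Z_\mu=\eu{-,z}$, cutting corresponds to decomposing $z$ in $K(W)_\CC\oplus K(W^\perp)_\CC$.

%=========================================================
\section{The Calabi--Yau-3 case}
%=========================================================
In this section $m=1$. Define
\[
 \Omega^0=\{Z\in\Hom(K,\CC)\mid\re Z(Y)\le0\text{ for all $\im Z$-semistable modules }Y\},
\]
and let $\Omega=\Omega(\h)$ be its interior.

\begin{proposition}\label{pp:Omega}
The central charge map is a homeomorphism $U\to\Omega$.
\end{proposition}
\begin{proof}
Let $\sigma\in U$ and $\theta=\im Z$. By Lemmas~\ref{lem:jump}(1) and~\ref{lem:tors}, the heart of $\sigma$ is the tilt $\A=\langle\F_\theta,\T_\theta[-1]\rangle$. So $Z$ determines $\sigma$, and $Z\in\Omega^0$. As the central charge map is a local homeomorphism, it embeds $U$ as an open subset of $\Omega$.

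Conversely, let $Z\in\Omega$ and $\theta=\im Z$. The charge $Z_0=-\dim+\ii\theta$ defines $\sigma_0\in U$ with $\h\subset\sli_0(\frac12,\frac32)$, and its heart is the above $\A$. A $\sigma_0$-semistable module $Y$ of slope $s=\theta(Y)/\dim Y$ is $(\theta-s\dim)$-semistable. Choose $\varepsilon>0$ such that $Z+(\varepsilon-\ii s)\dim\in\Omega^0$ whenever $|s|\le\varepsilon$. Then $\re Z(Y)\le-\varepsilon\dim Y$ if $|s|\le\varepsilon$. In particular, $Z$ is a stability function on $\A$.

Group the $\sigma_0$-HN factors of $F\in\A$ into three parts. The subobject $F_+$ collects the modules of slope in $[0,\varepsilon]$. The quotient $F_-$ collects the shifted modules of slope in $[-\varepsilon,0)$. The middle part $F_0$ collects the rest. Using the $\ell^1$-norm on classes,
\[
 -\re Z(F_+)\ge\varepsilon\|F_+\|,\qquad\theta(F_0)\ge\varepsilon\|F_0\|,\qquad\re Z(F_-)\ge\varepsilon\|F_-\|.
\]
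Let $F$ range over the subobjects of a fixed $E\in\A$. Then $\|F_+\|=-\re Z_0(F_+)$ is bounded by the $\sigma_0$-mass of $E$, and $\|F_0\|\le\theta(E)/\varepsilon$. So an upper bound on $\re Z(F)$ leaves only finitely many classes $[F]$. Hence the HN polygon of $E$ for $Z$ is polyhedral on the left, and $E$ has an HN filtration \cite[\S3]{Ba}.

If $E$ is $Z$-semistable, then $E_+=0$ when $\re Z(E)\ge0$, and $E_-=0$ when $\re Z(E)\le0$. In both cases the displayed inequalities bound $\|E\|$ by a fixed multiple of $|Z(E)|$. Thus $(Z,\A)$ is a stability condition. It has the same heart and the same slice of phase $1$ as $\sigma_0$, so it lies in $U$.
\end{proof}

We say that data $\mu'$ \emph{cluster at} $\mu$ if their chains contain the chain of $\mu$, their phases between $W_{j-1}$ and $W_j$ tend to $\phi_j$, and their phases after $W_k$ tend to the width.

\begin{theorem}\label{thm:3}
The map $\mu\mapsto Z_\mu$ is a bijection from the HN data of width $1$ onto $\Omega$. If $Z_{\mu'}\to Z_\mu$, then the $\mu'$ eventually cluster at $\mu$.
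\end{theorem}
\begin{proof}
The image contains $\Omega$ by Propositions~\ref{pp:datum} and~\ref{pp:Omega}. We show that it lies in $\Omega^0$, that the map is injective, and that the image is open.

\textbf{Step 1: an inequality.} Write $Z=Z_\mu$ and $\theta=\im Z=\theta_1+\cdots+\theta_k+\theta_\infty$, where
\[
 \theta_j=\sin(\pi\phi_j)\eu{-,d_j},\qquad\theta_\infty=\sum_{i\in J}\im\zeta_i\cdot\dim_i .
\]
Put $\theta_{>j}=\theta-\theta_1-\cdots-\theta_j$. We claim that
\begin{equation}\label{eq:pos}
 \theta_{>j}(Y)\ge0\qquad\text{for }Y\in\F_\theta\text{ and }0\le j\le k.
\end{equation}
Let $Y'\subset Y$ be the largest submodule with $\Hom(Y',W_j)=0$. Then $\theta_1,\ldots,\theta_j$ are nonpositive on $Y'$. The quotient $Y/Y'$ is filtered by submodules of objects of $W_j$. It therefore lies in $\h_J$, and $\Ext^1(Y/Y',W_j^\perp)=0$ because $A$ is hereditary. So $\theta_{>j}(Y/Y')\ge0$, and
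\[
 0\le\theta(Y')\le\theta_{>j}(Y')\le\theta_{>j}(Y).
\]

The case $j=k$ shows that $\dim_iY=0$ whenever $i\in J$ and $\zeta_i$ is not a negative real number. So $\theta_\infty(Y)=0$. For $k=0$ this gives $\theta(Y)=0$ and $\re Z(Y)\le0$. For $k\ge1$, put $c_j=\cot\pi\phi_j$, a strictly decreasing sequence. Summation by parts gives
\begin{equation}\label{eq:abel}
 c_1\theta(Y)-\re Z(Y)=\sum_{j=1}^{k-1}(c_j-c_{j+1})\,\theta_{>j}(Y)+\sum_{i\in J}|\zeta_i|\dim_iY\ \ge0 .
\end{equation}
Taking $\theta(Y)=0$ shows that $Z\in\Omega^0$.

\textbf{Step 2: injectivity.} Let $\F^\circ$ be the class of nonzero modules all of whose nonzero submodules have $\theta>0$. It is empty if $k=0$. For $k\ge1$ we claim that $c_1$ is the maximum of $\re Z/\theta$ on $\F^\circ$, and that the classes of the maximizers span $K(V_1)$.

Let $Y'$ be a nonzero submodule of a projective of $V_1$. Then $\theta_{>1}(Y')\ge0$ as in Step 1. Also $\Ext^1(Y',V_1)=0$ and $\Hom(Y',V_1)\ne0$, so $\theta_1(Y')>0$. Hence the nonzero projectives of $V_1$ lie in $\F^\circ$, and they attain the value $c_1$.

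Conversely, let $Y\in\F^\circ$ attain $c_1$. By \eqref{eq:abel}, $\theta_{>1}(Y)=0$ and $Y\in\h_J$. If we perturb $d_2,\ldots,d_k$, then $Y$ stays in $\F^\circ$, so \eqref{eq:pos} continues to hold. This forces $\eu{Y,K(V_j)}=0$ for $j\ge2$. So $[Y]$ is left orthogonal to $K(V_1^\perp)$, that is, $[Y]\in K(V_1)$.

Thus $Z$ determines whether $k=0$, in which case it clearly determines $\mu$. Otherwise it determines $\phi_1$, $V_1$ and $d_1$. Cut $\mu$ along $V_1$ and use induction on the rank.

\textbf{Step 3: openness.} Cut $\mu$ into one-phase data $\mu_j$ on the $V_j$, and a datum $\mu_\infty$ without phases on $V_\infty=\h_J^\perp$. The charge of $\mu_j$ lies in $\Omega(V_j)$, because $d_j$ is a chamber vector. The charge of $\mu_\infty$ lies in $\Omega(V_\infty)$, because it defines a stability condition with $V_\infty=\sli[1,2)$. By Step 2, each piece is the datum of the corresponding stability condition.

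Let $Z'$ be near $Z_\mu$, and decompose it along $K=\bigoplus K(V_j)\oplus K(V_\infty)$. By Propositions~\ref{pp:Omega} and~\ref{pp:datum}, each component is the charge of a datum. By Proposition~\ref{pp:HN}(5), the datum on $V_j$ has empty tail and phases near $\phi_j$, and the datum on $V_\infty$ has phases near $1$. The injectives of $V_\infty$ are the $I_i$ with $i\in J$. So these data concatenate to a datum $\mu'$ with charge $Z'$. This proves openness, and also the last assertion.
\end{proof}

\begin{corollary}\label{cor:chain}
Let $0\subsetneq W_1\subsetneq\cdots\subsetneq W_r$ be admissible subcategories, with $r\ge0$. The set $\Omega(W_\bullet)$ of charges of data whose chain contains $W_1,\ldots,W_r$ is open, nonempty and contractible. In particular, $\Omega$ is contractible.
\end{corollary}
\begin{proof}
Openness follows from Theorem~\ref{thm:3}. For a set $T$ of vertices, let $\Omega^T\subset\Omega$ be defined by $J\subset T$. We first show that $\Omega^T$ is contractible.

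A vertex $i$ lies outside $J$ if and only if $P_i$ has a quotient with $\theta>0$. Indeed, if $i\in J$, then $P_i$ and its quotients lie in $\sli[1,2)$. If $i\notin J$, then $l_{\h_J}P_i$ is a nonzero quotient in $\sli(0,1)$. So $\Omega^T$ is the preimage under $Z\mapsto\theta$ of an open set that is star-shaped about $\theta=\dim$. The fibres of $\Omega^0$ over $\theta$ are convex, hence so are those of its interior $\Omega$, and they contain $-\dim+\ii\theta$. Now apply $\bigstar$.

Cutting along $W_1,\ldots,W_r$ identifies $\Omega(W_\bullet)$ with an open subset of the contractible space
\[
 \Pi=\prod_{j=1}^r\Omega^\varnothing(W_j\cap W_{j-1}^\perp)\times\Omega^T(W_r^\perp),
\]
where $T$ indexes the indecomposable injectives of $\h$ that lie in $W_r^\perp$. The subset is defined by requiring the phases to increase from each factor to the next.

The shear $Z\mapsto Z+s\im Z$ preserves chains and tails, and adds $s$ to each $\cot\pi\phi_j$. Shearing the factors independently gives an action of $\RR^{r+1}$ on $\Pi$. For $p\in\Pi$, the set of $s$ with $s\cdot p\in\Omega(W_\bullet)$ is given by lower bounds on the differences $s_j-s_{j+1}$. So it is nonempty and convex. By $\bigstar$,
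\[
 \Pi\simeq\{(p,s)\mid s\cdot p\in\Omega(W_\bullet)\}\cong\Omega(W_\bullet)\times\RR^{r+1}.\qedhere
\]
\end{proof}

%=========================================================
\section{The Calabi--Yau-$N$ case}
%=========================================================
Now let $m\ge1$ be arbitrary. The central charge need no longer determine a point of $U$, so we compare with width $1$ by stretching the phases.

Fix an increasing homeomorphism $h\colon(0,1]\to(0,m]$ with $h(\phi)=\phi+m-1$ near $1$. For a datum $\mu$ of width $1$, let $h\mu$ be the datum of width $m$ obtained by replacing $\phi_j$ with $h(\phi_j)$ and $\zeta_i$ with $(-1)^{m-1}\zeta_i$. This is a bijection that preserves chains. Define
\[
 \kappa\colon U\to\Omega,\qquad\kappa(\sigma)=Z_\mu\quad\text{where }h\mu=\mu(\sigma).
\]

\begin{lemma}\label{lem:local}
The map $Z_\mu\mapsto Z_{h\mu}$ is continuous on $\Omega$, and $\kappa$ is a local homeomorphism.
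\end{lemma}
\begin{proof}
Suppose that data $\mu'$ cluster at $\mu$. Then $Z_{\mu'}\to Z_\mu$ if and only if $Z_{h\mu'}\to Z_{h\mu}$. To see this, cut along the chain of $\mu$. On $V_j$, the chamber vectors of $\mu'$ are nonnegative, so each condition says that their sum tends to $d_j$. On $\h_J^\perp$, the two charges eventually agree up to the sign $(-1)^{m-1}$.

Convergence in $\Omega$ implies clustering by Theorem~\ref{thm:3}, and convergence in $U$ implies it by Proposition~\ref{pp:HN}(5). So both maps are continuous. The central charge of $\sigma$ is a function of $\kappa(\sigma)$, so $\kappa$ is locally injective. Invariance of domain finishes the proof.
\end{proof}

\begin{lemma}\label{lem:bound}
Every point of $\Omega$ has a neighbourhood $\Omega'$ and a constant $\varepsilon>0$ such that every $\sigma\in\kappa^{-1}(\Omega')$ satisfies
\begin{enumerate}
\item $\h\subset\sli[\varepsilon,m+1-\varepsilon]$, and
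\item $|Z(E)|\ge\varepsilon\|[E]\|$ for all semistable $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\nu=((V_j,\phi_j,d_j);(\zeta_i)_{i\in J})$ be the datum of width $m$ that corresponds to the given point. For small $\Omega'$, the data $\mu(\sigma)$ cluster as closely as we like at $\nu$, and $Z$ is as close as we like to $Z_\nu$.

(1) The phases occurring in $\h$ are at least the first HN phase of $\Gamma$. This gives the lower bound. For the upper bound, fix $\psi\in(m-1,m)$ above all the $\phi_j$, so that $W(\psi)=\h_J$. Let $X$ be the top HN factor of a module, and suppose that its phase exceeds $\psi+1$. By the dual of Lemma~\ref{lem:jump}(1), $X$ is a module. By Proposition~\ref{pp:HN}(4), it lies in ${}^\perp\h_J$. So $Z(X)$ is a nonnegative combination of the numbers $Z(\widetilde S_i)$, which are close to the $\zeta_i$. These numbers lie in a fixed sector of angle less than $\pi$ whose arguments are bounded away from $\pi(m+1)$. This bounds the phase of $X$ away from $m+1$.

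(2) We cut $\mu(\sigma)$ into $m$ data of width $1$ and use the support property in the Calabi--Yau-3 case.

\textbf{Step 1: the layers.} Choose $a,\eta>0$ so small that $a+2\eta$ is less than $1$ and less than every $\phi_j$, and no $\phi_j$ lies in $\ZZ+[a,a+2\eta]$. Let $b$ range over $[a,a+2\eta]$. For small $\Omega'$ we have $\sigma_b\in U$, and the categories
\[
 L_r=W(r+b),\qquad0\le r<m,
\]
do not depend on $b$ or $\sigma$. Note that $L_0=0$. Put $L_m=\h$, and for $0\le r<m$ put $B_r=L_{r+1}\cap L_r^\perp$ and $u_r=t_{L_r}$.

Cut $\mu(\sigma)$ along the $L_r$. The piece on $B_r$ has charge $Z\circ u_r$, as in the proof of Proposition~\ref{pp:datum}. It becomes a datum of width $1$ after rotation by $r+a$ if $r<m-1$, and by $m-1$ if $r=m-1$. Apply Theorem~\ref{thm:3} and Proposition~\ref{pp:Omega}, and undo the rotation. We obtain a stability condition $\sigma^r=(Z\circ u_r,\sli^r)$ on the Calabi--Yau-3 category of $B_r$. By Proposition~\ref{pp:HN}(2), its rotation $(\sigma^r)_{r+b}$ lies in the standard window for every $b$. The $\sigma^r$ stay close to the stability conditions defined in the same way by $\nu$. So they satisfy the support property with a uniform constant.

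\textbf{Step 2: comparison of hearts.} We claim that for $Y\in\D^b(B_r)$,
\begin{equation}\label{eq:hearts}
 u_rY\in\sli(b,b+1]\iff Y\in\sli^r(b,b+1].
\end{equation}
Consider $\sigma'=u_r^{-1}\sigma_{r+b}\in U$. We check the hypotheses of Lemma~\ref{lem:tors} for $\sigma'$ and $B_r$.

Let $Y\in B_r$. Then $u_rY=\fib(Y\to l_{L_r}Y)$. By Proposition~\ref{pp:HN}(4) and the definition of $U$, we have $Y\in\sli(<r+b+2)$ and $l_{L_r}Y\in\sli(\le r+b+1)$. Hence $B_r\subset\sli'(0,2)$.

Next, the $\sigma'$-truncation $Y_{\le1}$ is a module. By Proposition~\ref{pp:HN}(4) for $\sigma'$, it lies in the subcategory generated by those $V$ of $\sigma$ whose phases are in $(r+b,r+b+1]$. By Proposition~\ref{pp:HN}(3) for $\sigma_b$, this subcategory is contained in $B_r$.

So Lemma~\ref{lem:tors} applies to both $\sigma'$ and $(\sigma^r)_{r+b}$. They have the same charge on $B_r$, and therefore induce the same torsion pair. Since objects of $\D^b(B_r)$ are sums of shifted modules, \eqref{eq:hearts} follows.

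\textbf{Step 3: projecting to the layers.} For $X\in\D^b(A)$, put $p_rX=\fib(l_{L_{r+1}}X\to l_{L_r}X)$. It lies in $u_r\D^b(B_r)$, and $[X]=\sum_r[p_rX]$. We claim that if a module $X$ lies in $\sli(k+b,k+b+1]$, where $0\le k\le m$, then so does each $p_rX$.

By Proposition~\ref{pp:HN}(4), $l_{L_r}X=0$ for $r<k$ and $l_{L_r}X=X$ for $r>k$. This settles $k=0$ and $k=m$. For $0<k<m$, the only terms left are the outer terms of
\[
 f_{L_k}X\to X\to l_{L_k}X .
\]
By Proposition~\ref{pp:HN}(4) again, the left one is a cone of objects in $\sli(>k+b)$, and the right one is a cone of objects in $\sli(\le k+b)$. So they lie in $\sli(>k+b)$ and $\sli(\le k+b+1)$ respectively. The triangle gives the other two bounds.

\textbf{Step 4: conclusion.} Let $E$ be semistable. After a shift, its phase lies in $(b,b+1]$ for two values of $b$ that differ by $\eta$. Let $\Delta$ be the intersection of these two intervals; it has length $1-\eta$. Apply Lemma~\ref{lem:coh} to both $\sigma_b$, and then Steps 3 and 2. This gives
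\[
 [E]=\sum_r u_r[Y_r]\qquad\text{with }Y_r\in\sli^r(\Delta).
\]
The charges of all the HN factors of the $Y_r$ lie in one sector of angle $\pi(1-\eta)$ and add up to $Z(E)$. So the sum of their absolute values is at most $|Z(E)|/\sin(\pi\eta/2)$. The uniform support property of the $\sigma^r$ now proves (2).
\end{proof}

\begin{theorem}\label{thm:N}
The map $\kappa\colon U\to\Omega$ is a homeomorphism. In particular, $\sigma\mapsto\mu(\sigma)$ is a bijection from $U$ to the HN data of width $m$.
\end{theorem}
\begin{proof}
Take a path in $\Omega$ and a lift defined on $[0,t_0)$. By Lemma~\ref{lem:local}, the central charges of the lift converge as $t\to t_0$. By Lemma~\ref{lem:bound}(2) and the deformation theorem, the lift converges in $\Stab\D$. By Lemma~\ref{lem:bound}(1), the limit lies in $U$. So the local homeomorphism $\kappa$ lifts paths, and is therefore a covering map.

The base $\Omega$ is connected, so it remains to find a fibre with one point. Take a datum with $k=0$. A stability condition has this datum if and only if $\h=\sli[m,m+1)$ and $Z(S_i)=\zeta_i$ for all $i$. There is exactly one such stability condition.
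\end{proof}

%=========================================================
\section{Contractibility}
%=========================================================
For $g\in\Br Q$, define the open set
\[
 O_g=\{\sigma\in\Stab\D\mid\sigma_a\in gU\text{ for some }a\in(0,m)\},
\]
and let $\mathcal S$ be the union of the $O_g$.

\begin{lemma}\label{lem:closed}
The set $\mathcal S$ is open and closed in $\Stab\D$, and contains $\bigcup_ggU$ as a dense subset.
\end{lemma}
\begin{proof}
Let $\sigma\in U$. By Proposition~\ref{pp:HN}(2) and duality, $\sigma_a\in\bigcup_ggU$ for all real $a$ outside a discrete set. Hence $\mathcal S$ is the union of all rotations of the sets $gU$, and $\bigcup_ggU$ is dense in it.

Let $\sigma'$ lie in the closure of $\mathcal S$. After rotating and translating, we may assume that its slicing is at distance less than $\frac12$ from that of some $\sigma\in U$. Then Lemma~\ref{lem:jump}(3) applies to $\sigma'_{1/2}$, and shows that $\sigma'\in\mathcal S$.
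\end{proof}

\begin{proposition}\label{pp:cover}
Let $g_0,\ldots,g_r$ be distinct elements of $\Br Q$, listed in order of degree. The intersection $O=O_{g_0}\cap\cdots\cap O_{g_r}$ is nonempty if and only if $g_j=g_0t_{W_j}$ for a chain $0\subsetneq W_1\subsetneq\cdots\subsetneq W_r$ of admissible subcategories. In that case it is contractible.
\end{proposition}
\begin{proof}
We may assume $g_0=1$. By Proposition~\ref{pp:HN}(2), for each $\sigma$ the sets $\{a\mid\sigma_a\in gU\}$ are intervals, and the nonempty ones occur in order of strictly increasing $\deg g$. Two points of $(0,m)$ differ by less than $m$. So the condition is necessary, by Proposition~\ref{pp:HN}(3) and \eqref{eq:mult}.

Assume that it holds, and consider
\[
 Y=\{(\sigma,a)\in O\times(0,m)\mid\sigma_a\in U\}.
\]
By $\bigstar$, $Y\simeq O$. The map $(\sigma,a)\mapsto(\sigma_a,a)$ identifies $Y$ with the set of pairs $(\sigma',a)$ such that $\sigma'\in U$, the chain of $\mu(\sigma')$ contains $W_1,\ldots,W_r$, and $0<a<m-\phi$. Here $\phi<m$ is the phase at which that chain reaches $W_r$, with $\phi=0$ if $r=0$. By $\bigstar$ again, $Y\simeq\kappa^{-1}(\Omega(W_\bullet))$. This is nonempty and contractible by Theorem~\ref{thm:N} and Corollary~\ref{cor:chain}.
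\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:0} and Corollary~\ref{cor:0}]
The first statement of the theorem is Theorem~\ref{thm:N}.

By Proposition~\ref{pp:cover} and the nerve theorem, $\mathcal S$ is homotopy equivalent to the simplicial complex $\mathcal N$ with vertex set $\Br Q$ and simplices $\{g,gt_{W_1},\ldots,gt_{W_r}\}$. The vertices of a simplex have distinct degrees, and they determine the chain by Lemma~\ref{lem:twist}(2). So $\Br Q$ acts freely on $\mathcal N$, and by \eqref{eq:mult} the quotient is $\mathbf K$. The covering $\mathcal N\to\mathbf K$ is classified by the homomorphism
\[
 \pi_1\mathbf K\to\Br Q,\qquad[W]\mapsto t_W .
\]
We check that this is an isomorphism. The group $\pi_1\mathbf K$ has generators $[W]$ and relations $[W]=[W'][W\cap W'^\perp]$. It is thus generated by the classes of rank one, and mutation replaces such a class by a conjugate. By transitivity of mutation, the classes of the simples $S_i$ generate. The relations in the Serre subcategories of types $A_1\times A_1$ and $A_2$ show that these classes satisfy the Artin relations. We get a surjection $\Br Q\to\pi_1\mathbf K$ whose composite with the displayed map is the identity.

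Hence $\mathcal N$ is the universal cover of $\mathbf K$. In particular $\mathcal S$ is connected, so $\mathcal S=\Stab^\circ\D$ by Lemma~\ref{lem:closed}. With Lemma~\ref{lem:disjoint}, this proves the second statement. By Theorems~\ref{thm:DPS} and~\ref{thm:O1}, $\mathbf K$ is aspherical. So $\Stab^\circ\D$ is contractible.

Finally, each point of $\Stab^\circ\D$ lies in a rotation of some $gU$. This is an open set whose translates are pairwise disjoint. So the action of $\Br Q$ is free, and it is properly discontinuous because it preserves Bridgeland's metric. The corollary follows.
\end{proof}

\end{document}
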